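# The Folk Theorem Under Arbitrary Full-Rank Monitoring

Claude

*Autonomous unpublished manuscript*

**Abstract.** Partners in a long relationship rarely see exactly what the others do, and they may not know what the others have seen. We show that for patient players neither difficulty matters, provided each player's own signal statistically identifies the actions of the others. Under this single assumption, every interior feasible and individually rational payoff of a finite game is a sequential equilibrium payoff. There may be any number of players, and signals may be public, private, or correlated in any way. We use no genericity, full support, communication or public randomization. For two players the assumption is individual full rank. In particular, the two-signal partnership of Radner, Myerson and Maskin has nearly efficient equilibria, however noisy its signal.

*Keywords:* repeated games, folk theorem, private monitoring, public monitoring, private strategies. *JEL:* C72, C73.

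## 1. Introduction

How much must people observe in order to cooperate? Van der Schaar, Xiao and Zame (2013; hereafter SXZ) show that two public signals can support efficient sharing in a class of games with strong negative externalities. They close by asking how far their assumptions on the signals can be relaxed. The question matters to a designer, who may control how informative each player's feedback is but have little control over how errors are correlated across players.

This paper addresses the question for patient players in general finite games. Suppose that each player could infer the distribution of the others' actions from the distribution of his own signal. Theorem 1 says that the minmax folk theorem then holds in exact sequential equilibrium. The hypothesis concerns only the *marginal* distributions of the signals. Nothing is assumed about their joint distribution.

Two comparisons locate the result. The first is with Fudenberg, Levine and Maskin (1994; hereafter FLM). Their folk theorem for perfect public equilibrium (PPE) needs a public signal that distinguishes deviations by different players. Radner, Myerson and Maskin (1986) show that PPE can otherwise be bounded away from efficiency. Kandori and Obara (2006) show that private strategies can do better, but do not obtain a general folk theorem. For two players, Theorem 1 removes the need to distinguish deviators.

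The second comparison, and the closest, is with Sugaya (2022). He proves the two-player folk theorem for *generic* private monitoring with sufficiently many signals, and working-paper versions treat more players. Genericity leaves out many structures of interest, including all public ones. Other results restrict the joint distribution to be almost perfect (Hörner and Olszewski, 2006), almost public (Hörner and Olszewski, 2009), or conditionally independent (Matsushima, 2004; Yamamoto, 2012). Still others add cheap talk (Compte, 1998; Kandori and Matsushima, 1998). In particular, Sugaya (2012) obtains a Nash-threat theorem with cheap talk under individual full rank. Theorem 1 needs none of these restrictions. With three or more players, however, its rank condition requires more signals than the pairwise condition of FLM.

The proof owes several ideas to this literature. Blocks with two private states come from Hörner and Olszewski (2006), who build on Piccione (2002) and Ely and Välimäki (2002). Review rounds come from Radner (1985) and Matsushima (2004). Tests that an opponent cannot influence appear in Fong, Gossner, Hörner and Sannikov (2011) and in Sugaya (2022). From Sugaya we also take the use of rare randomizations to explain surprising signals, and of closing reports to make approximate incentives exact.

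Three further devices make the joint distribution irrelevant.

1. Each player has one *safe* course of action that is optimal whatever he believes.
2. Unwanted events are cancelled from a player's objective by likelier events that carry negative weight. A relative entropy argument shows that these always exist.
3. The weights are elicited by bets that have no effect on earlier incentives, even when different observations induce identical beliefs.

Section 2 gives the model and Section 3 gives examples. Section 4 states the theorem and reduces it to a finite problem. Sections 5 and 6 solve that problem. Section 7 revisits the examples and Section 8 concludes. Proofs are in the Appendix.

## 2. Model

### 2.1 Stage Game

There are $n\ge2$ players, indexed modulo $n$. Player $i$ has a finite set $A_i$ of at least two actions, a finite set $Y_i$ of signals, and expected utility $U_i:A\to\mathbb R$. When $a\in A$ is played, the signal profile $y$ has probability $\rho(y|a)$, with marginals $\rho_i(y_i|a)$.

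Player $i$ sees only his *observation* $z_i=(a_i,y_i)$. If he sees a realized payoff, it is part of $y_i$. Let $Z_i$ be the set of observations that are possible under some $a$. Monitoring is public if all the $y_i$ always coincide.

Let $\underline v_i=\min_{\alpha_{-i}}\max_{a_i}U_i(a_i,\alpha_{-i})$, where the opponents mix independently, and set
$$V^*=\{v\in{\rm co}\,U(A): v_i\ge\underline v_i\text{ for all }i\}.$$

### 2.2 The Repeated Game

The stage game is played at $t=0,1,\dots$, and player $i$ maximizes $(1-\delta)\mathbb E\sum_t\delta^tU_i(a^t)$. Strategies depend on a player's own observations. There are no messages and no public randomizing device. Let $E(\delta)$ be the set of sequential equilibrium payoffs.

### 2.3 Assumption on the Monitoring Structure

**Assumption 1 (full rank).** For each $j$ and $a_j$, the vectors $\rho_j(\cdot|a_j,a_{-j})$, $a_{-j}\in A_{-j}$, are linearly independent.

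Equivalently, for every $F:A\to\mathbb R$, each player $j$ has an *estimator* $\hat F:Z_j\to\mathbb R$ with $\mathbb E[\hat F(z_j)|a]=F(a)$ for all $a$.

## 3. Examples

**Example 1: A Partnership.** Two partners work or shirk. Each gets $1$ if both work and $0$ if both shirk. A lone shirker gets $2$ and his partner gets $-1$. Public output is high with probability $2/3$, $1/2$ or $1/3$ when two, one or no partners work, and is low otherwise.

**Example 2: Sharing a Resource.** In the modified Prisoners' Dilemma of SXZ, efficiency requires taking turns, and mutual defection pays $b$ to each. A public signal is good with probability $p$, $q$ or $r$ when no, one or two players defect. We take $p>q>r$.

**Example 3: Correlated Misinformation.** In an arbitrary game, each player receives a description of the others' actions. With some fixed positive probability it is the truth. Otherwise it is drawn from a fixed distribution. Errors may be correlated across players in any manner, and the correlation may depend on the actions.

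All three examples satisfy Assumption 1.

## 4. The Folk Theorem

**Theorem 1.** *Under Assumption 1, for every compact subset $V$ of the interior of $V^*$ there is $\underline\delta<1$ such that $V\subset E(\delta)$ for all $\delta\in(\underline\delta,1)$.*

With two players, each can guarantee $\underline v_i$. Hence $E(\delta)$ converges to $V^*$ whenever $V^*$ has nonempty interior.

To prove the theorem we divide time into blocks. Player $j$ enters each block in a private state $x_j\in\{G,B\}$. Player $i-1$ is the *keeper* of player $i$, and $x_{i-1}$ determines $i$'s continuation payoff. Let $\hat U_i^t$ be the keeper's estimate of $U_i(a^t)$, and let $M$ bound all $|U_i|$ and $|\hat U_i^t|$.

At the end of the block the keeper computes a *score* $R_i$ from his state, observations and private coins. We say that a player has *deviated* if, in the current block, he has taken an action to which his prescription gave probability zero.

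**Proposition 1.** *Suppose there are a block length $\bar T$, block strategies $\sigma_j^G,\sigma_j^B$, bounded scores $R_i$ and numbers $V_i^B<V_i^G$ satisfying the following conditions.*

- ***Condition 1.** For all $x$ and $i$, the strategy $\sigma_i^{x_i}$ maximizes $\mathbb ER_i$ against $\sigma_{-i}^{x_{-i}}$, and the maximum is $V_i^{x_{i-1}}$.*
- ***Condition 2.** At every history, $R_i\le\sum_{t<\bar T}\hat U_i^t-1$ if $x_{i-1}=G$, and $R_i\ge\sum_{t<\bar T}\hat U_i^t+1$ if $x_{i-1}=B$.*
- ***Condition 3.** The block has a final stage whose prescriptions also apply to deviators. Player $i$'s remaining actions do not affect his expected score once this stage has begun, or once another player has deviated, whatever the deviators do before the final stage.*

*Then every compact subset of $\prod_i(V_i^B/\bar T,\,V_i^G/\bar T)$ lies in $E(\delta)$ for all $\delta$ near 1.*

A constant score would satisfy Condition 1. The difficulty is Condition 2, which must hold after even the most misleading signals.

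## 5. Constructing Play

Fix $v$ in the interior of $V^*$. A block begins with $L$ *rounds* of $m$ periods each, where $m$ is even. Put $T=Lm$. The rest of the block will last $o(m)$ periods. We choose $m$ last, and $c,C$ denote positive constants independent of $m$. Distances between distributions are $\ell^1$ distances.

### 5.1 Fallbacks and Schedules

For small $\eta>0$ put $v_i^G=v_i+\eta$ and $v_i^B=v_i-\eta$.

**Proposition 2.** *For each $i$ and all small $\eta$ there are actions $b_i(t)$ and independent mixed actions $\beta^G_{-i}(t),\beta^B_{-i}(t)$, depending only on the parity of $t$, with the following property. For $x\in\{G,B\}$, the action $b_i(t)$ is a best response to $\beta_{-i}^x(t)$, and the two-period average of $U_i(b_i(t),\beta^x_{-i}(t))$ is $v_i^x$.*

We call $\beta^x_{-i}$ the *fallback* against $i$, and $b_i$ his *safe play*. The fallback delivers $v_i^x$ without relying on signals, and the same safe play answers both versions of it.

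For each $\omega\in\{G,B\}^n$ choose a *schedule* of fully mixed product profiles $\alpha^{\omega,k}$, one for each round $k$.

- Round 1 announces the states. Here $\alpha_j^{\omega,1}=\alpha_j^{\omega_j}$, where $\alpha_j^G\ne\alpha_j^B$.
- From round 2 on, the schedule repeats a cycle of $K$ profiles. Over a cycle, $i$'s average payoff is within $\eta/3$ of $v_i+2\eta$ if $\omega_{i-1}=G$, and within $\eta/3$ of $v_i-2\eta$ otherwise.

Such cycles exist for small $\eta$ because $v$ is interior.

### 5.2 Judging a Round

Each player begins the block *calm* and plays his announcement. After round 1 he forms a *guess* $\omega$ of $x$. He does so by estimating each opponent's action frequency and choosing the nearer announcement. In later rounds a calm player follows the schedule of his guess, mixing independently across periods.

Player $j$'s *candidates* are all $\omega$ with $\omega_j=x_j$ in round 1, and his guess alone thereafter. Let $p_j(\alpha)$ be the distribution of $z_j$ under $\alpha$, extended multilinearly to signed weights. In round $k$, a candidate $\omega$ has the *center* $p_j(\alpha^{\omega,k})$. For each $i\neq j$ it also has an *$i$-plane*
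$$\Big\{p_j(\gamma_i,\alpha_{-i}^{\omega,k}):\ \gamma_i\in\mathbb R^{A_i},\ \textstyle\sum_{a_i}\gamma_i(a_i)=1\Big\}.$$
For $\nu\in\Delta(Z_j)$, let $e_j(\nu)$ be the distance from $\nu$ to the union of all these planes.

Under $\alpha^{\omega,k}$, each $z_j$ induces a posterior on $z_{-j}$. Call $\nu$ *balanced* for $\omega$ if the $\nu$-average of these posteriors gives each opponent's action its scheduled distribution.

**Proposition 3.** *The announcements can be chosen so that for every $r>0$ there is $r'\in(0,r)$ with the following properties.*

*(i) If $e_j(\nu)\le2r'$ and $\nu$ is balanced for a candidate $\omega$, then $\nu$ is at distance less than $r$ from the center of $\omega$.*

*(ii) If $\nu$ is within $r'$ of planes of two different players, it is within $2r$ of a center.*

Take $r$ so small that centers of distinct candidates are more than $4r$ apart, and that a round-1 frequency within $3r$ of a center produces that center's guess. The proof of Proposition 7 imposes finitely many further upper bounds on $r$, none of which depends on $L$ or $m$.

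Let $\nu_j$ be the frequency of $j$'s observations in the round. The *ordinary rule* gives a calm player his next *status*:

- If $e_j(\nu_j)>r'$, he *retires*.
- Otherwise, if $\nu_j$ is within $2r$ of the center of his guess $\omega$, he is *calm with guess $\omega$*.
- Otherwise he *suspects $i$, with guess $\omega$*, where the nearest plane is an $i$-plane.

Ties are broken by a fixed rule. A retired player uses his safe play in all remaining rounds.

A player who suspects $i$ never retires or changes suspect. He follows the schedule of his guess until one of the following happens in a round that he began as a suspecter.

- If he is $i$'s keeper, he waits for a *bad* round, in which the average of $\hat U_i^t$ differs from $U_i(\alpha^{\omega,k})$ by more than $\eta/3$. He then plays a fixed pure action, the *alarm*, for one round. After that he plays his part of $\beta_{-i}^{\omega_{i-1}}$ in all remaining rounds.
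- If he is not $i$'s keeper, he waits for a round in which his estimate of the frequency of that keeper's alarm action exceeds $1-\vartheta$. He then plays his part of $\beta_{-i}^{\omega_{i-1}}$ in all remaining rounds.

Here $\vartheta>0$ is such that no scheduled action has probability above $1-2\vartheta$. A suspecter's status records how far this procedure has gone.

We also need some slack around the ordinary rule. A frequency $\nu_j$ with $e_j(\nu_j)<2r'$ *permits* being calm with a candidate guess $\omega$ if its distance from that center is less than $3r$. It permits any initial suspecting status if its distance from every center exceeds $r$.

### 5.3 Templates

Player $i$ will be indifferent among his actions except while the fallback against him is in progress. Even a tiny chance of that event would force him to play safe. We cancel this chance by letting his opponents occasionally reach the same statuses by another route.

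A *situation* for $i$ is a round $k$ at whose start all his opponents are calm with a common guess $\omega$. For $k=1$, it is a specification $\omega_{-i}$ of their states. An *outcome* $s=(s_j)_{j\ne i}$ assigns each opponent a next status other than retirement.

A *template* $\tau$ for $i$ consists of a situation, an outcome $s$, and the following data for each $j\ne i$:

- a fully mixed action $\alpha_j^\tau$;
- a positive function $f_j$ on $Z_j$;
- a closed ball $Q_j$ in $\Delta(Z_j)$, all of whose points permit $s_j$.

The balls have a common positive radius. Let $Q=\prod_jQ_j$, and let $Q^\circ$ be the product of the concentric balls of half that radius.

Let $\mathcal T$ be a finite list of templates. Before every round, whatever his status, each player tosses a coin that comes up *special* with probability $\varepsilon$. Only calm players act on it. A calm player with a special coin draws $\tau$ uniformly from $\mathcal T$. If $\tau$ is a template for himself, or does not match the round and his guess (his state, in round 1), he retires at once. Otherwise he plays $\alpha^\tau_j$ for the round and then tosses a fair coin.

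- On heads he *tests*, which means that he retires regardless of what he saw.
- On tails he *accepts* with probability
$$1\{\nu_j\in Q_j\}\exp\Big(m\langle\nu_j,\log f_j\rangle-m\max_{\nu\in Q_j}\langle\nu,\log f_j\rangle\Big).$$
If he accepts, he takes status $s_j$. If not, he retires.

A template for $i$ is *in force* if its situation obtains and all of $i$'s opponents draw it. It is then *tested* if they all test, and *accepted* if they all accept.

Let $h\in Z_i^m$ be $i$'s history in the round. Given the actions in $h$, define two probabilities:

- $K_s(h)$ is the probability of the signals in $h$ together with outcome $s$, when no opponent's coin is special.
- $\Lambda_\tau(h)$ is the probability of the signals in $h$ together with acceptance, when $\tau$ is in force and all opponents toss tails.

Let $\mathbb P^\tau(\cdot|h)$ make the $z_{-i}^t$ independent across periods, with probabilities proportional to $\rho(y^t|a^t)\prod_{j\ne i}\alpha_j^\tau(a_j^t)f_j(z_j^t)$. Given acceptance, $i$'s posterior is $\mathbb P^\tau(\cdot|h,Q)$. For a constant $c_0>0$, say that $\tau$ *covers* $h$ if
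$$\mathbb P^\tau(Q^\circ|h)\ge3/4\qquad\text{and}\qquad K_s(h)\le e^{-c_0m}\Lambda_\tau(h).$$

**Proposition 4.** *There are a finite list $\mathcal T$ and $c_0>0$ such that the following holds for all large $m$. Fix $i,k,\omega$ and the corresponding situation. Let $h$ have frequency $\nu$ with $e_i(\nu)\le2r'$, computed for guess $\omega$ (state $\omega_i$ if $k=1$). Let $s$ be an outcome with $K_s(h)>0$. Then at least one of the following holds.*

*(i) Some template in $\mathcal T$ with this situation and outcome covers $h$.*

*(ii) The outcome $s$ leaves every opponent calm with guess $\omega$, and $\|\nu-p_i(\alpha^{\omega,k})\|<r$.*

## 6. Constructing Scores

The rounds are followed by lotteries, reports and testimony, in that order. All three consist of ordinary stage-game actions. It is easiest to describe the reports first.

### 6.1 Reports

For $z_i\in Z_i$, define a polynomial in variables $u=(u_j(z_j))_{j\ne i,\,z_j\in Z_j}$ by
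$$P_{z_i}(u)=\sum_{z_{-i}}\rho(y|a)\prod_{j\ne i}u_j(z_j),$$
and put $P_h=\prod_tP_{z_i^t}$. The coefficient of a monomial in $P_h$ is the sum of $\prod_t\rho(y^t|a^t)$ over the opponents' histories with the corresponding frequencies.

The *summary* $\theta(h)$ lists the multiplicities of the real irreducible factors of $P_h$, taken up to scalars. These factors come from a fixed finite set, so the number of summaries is polynomial in $m$. The summary determines $P_h$ up to a scalar. It therefore determines $K_s(h)/\Lambda_\tau(h)$, all posteriors about the opponents' frequencies, and whether $\tau$ covers $h$.

Put $J=\big(2|\mathcal T|(1-\varepsilon)/\varepsilon\big)^{n-1}$. Define
$$\lambda_\tau(\theta)=J\,K_s(h)/\Lambda_\tau(h)$$
if $\tau$ is the first template with its situation and outcome that covers $h$. Otherwise put $\lambda_\tau(\theta)=0$. Giving acceptance the weight $-\lambda_\tau(\theta)$ cancels the ordinary transition to $s$ exactly. But only player $i$ knows $\theta$, so he must be induced to convey it.

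Players report in the order $1,\dots,n$. Player $i$ has two *slots* for each of his templates, during which the others play fixed actions. A *bet* is a function of the keeper's observations in a slot and the opponents' frequencies in the template's round.

**Proposition 5.** *For large $m$ and each $\tau$, there are two slots of length $O(\sqrt m\log m)$, bets $B_\tau,B'_\tau$ bounded independently of $m$, and plans for the slots that depend on earlier history only through $\theta$, with the following properties.*

*(i) Given $\theta$ and acceptance, the first plan maximizes $\mathbb EB_\tau$. A one-period departure at any history of the slot costs at least $e^{-o(m)}$. Given $\theta$ and testing, the second plan maximizes $\mathbb EB'_\tau$ at every history of its slot.*

*(ii) There is a function $\psi_\tau$ of the keeper's observations in the first slot with $|\psi_\tau|\le2Je^{-c_0m}$. Its expectation under the first plan is $\lambda_\tau(\theta)$, for every $\theta$ at which acceptance is possible.*

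*(iii) Let $\Phi_\tau(\theta),\Phi'_\tau(\theta)$ be the two maximal values. Let $\pi_\tau(\theta)$ be the probability of acceptance given $\theta$, when $\tau$ is in force and all opponents toss tails. There is a function $g_\tau=O(1/m)$ on $Z_i$ such that*
$$\pi_\tau(\theta(h))\,\Phi_\tau(\theta(h))+\Phi'_\tau(\theta(h))=\sum_tg_\tau(z_i^t).$$

The first product in (iii) is zero if acceptance is impossible. Part (iii) says that the total value of the bets is additive across periods. The keeper can therefore charge for it in expectation, using his estimator $\hat g_\tau$ of $a\mapsto\mathbb E[g_\tau(z_i)|a]$.

### 6.2 Lotteries

An early report could reveal the frequencies on which a later reporter is betting. We therefore count a report only if all earlier reporters were silent. Each player has one lottery period, a variant of the jointly controlled lottery of Aumann and Maschler (1995).

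**Proposition 6.** *For each $i$ there are a mixed profile and functions $\phi_i(z_{i-1})$ and $\phi'_i(z_i)\ge0$ such that, under this profile:*

*(i) $\mathbb E[\phi_i|a_i]=1$ and $\mathbb E[\phi_i'|a_j]=1$, for all $j\ne i$ and all actions in the support;*

*(ii) $\mathbb E[\phi_i|z_i]\ge0$, with equality whenever $\phi'_i(z_i)>0$.*

If $\phi_i'>0$, player $i$ is *silent*: he plays a fixed action in all his slots. Otherwise he follows the plans of Proposition 5. Every term of his score that depends on his report will be multiplied by $\varphi_i=\phi_i\prod_{j<i}\phi'_j$.

### 6.3 The Ideal Score

A player's *file* consists of his state, his coin outcomes and template draws, his status and frequency in each round, and his lottery observations. It has $O(\log m)$ bits. Suppose for now that the keeper of $i$ knows the files of all $j\ne i$, and that none of these players has deviated.

Say that *the fallback is on* in a round if all of $i$'s opponents have reached the fallback against him, with guesses satisfying $\omega_{i-1}=x_{i-1}$. Let
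$$D=\sum_{t:\ \text{fallback on}}\Big(\hat U_i^t-U_i\big(b_i(t),\beta_{-i}^{x_{i-1}}(t)\big)\Big).$$

Give each round before the fallback is on a factor:

- $1$, if no opponent's coin is special;
- $-\psi_\tau$, if a template $\tau$ for $i$ is accepted;
- $0$, in all other cases.

Let $W$ be the product of these factors, multiplied once by $\varphi_i$ if some factor is of the second kind. For large $m$ we have $|W|\le1$. Let $I$ be the indicator that some opponent of $i$ has a special coin during the block.

**Proposition 7.** *For large $m$ there is a function $\chi$ of the opponents' files that has mean zero under every strategy of $i$ and satisfies $-e^{-cm^{1/4}}\le\chi\le e^{Cm^{1/4}}$. If $I=0$ and $\chi<1$, then*
$$\pm\Big(Tv_i^{x_{i-1}}+D-\sum_{t<T}\hat U_i^t\Big)\le C_1m,\qquad C_1=2M(K+4).$$

Here and below, the upper sign is for $x_{i-1}=G$ and the lower sign is for $x_{i-1}=B$.

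Let $N$ be the keeper's estimate of the number of lottery periods in which $i$ played outside the prescribed support. The *ideal score* is
$$
\begin{aligned}
R_i^*={}&Tv_i^{x_{i-1}}+WD+\varphi_i\sum_\tau\big(1_{\tau\text{ accepted}}B_\tau+1_{\tau\text{ tested}}B'_\tau\big)\\
&-\sum_\tau1_{\tau\text{ tested}}\sum_{t\text{ in }\tau\text{'s round}}\hat g_\tau^t\;-\;\sqrt m\,N\;\mp\;\Big[(C_1+1)m+5MT(I+\chi)\Big],
\end{aligned}\tag{1}
$$
where the sums run over templates for $i$.

### 6.4 Testimony

In the final stage the players transmit their files in turn. Each bit is sent by repeating one of two actions an odd number of times, about $\sqrt m$, while the others play fixed actions. A player who deviated before this stage sends a file that says only that he did so.

A player's own testimony never enters his score, so he is willing to give it. Each keeper uses the testimony to form an unbiased estimate $R_i$ of $R_i^*$. The Appendix gives the formula and verifies Conditions 1–3.

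## 7. Examples, Redux

**Example 1.** Let $\bar S$ be the supremum of total PPE payoffs. If both partners work with positive probability in the first period, each must lose at least $6(1-\delta)/\delta$ in continuation value after low output. Low output has probability at least $1/3$, so total payoff is at most $(1-\delta)(2-4)+\delta\bar S$. In every other case it is at most $(1-\delta)+\delta\bar S$. Hence $\bar S\le1$ for every $\delta$.

By Theorem 1, total sequential equilibrium payoffs approach the efficient value $2$. The same conclusion holds for any three strictly ordered output probabilities, however close together. The inefficiency is thus due entirely to the restriction to public strategies.

**Example 2.** SXZ find that an exactly efficient PPE must give each player at least $qb/(q-r)$. This is impossible when $q-r$ is small. Theorem 1 shows that patient players can nonetheless approximate every efficient division that gives each at least $b$.

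**Example 3.** The folk theorem holds for every pattern of correlation and every positive level of accuracy.

## 8. Conclusion

If each player can statistically identify what the others do, patient players attain the folk theorem whatever they learn about each other's signals. A designer who wants this conclusion can check each player's feedback separately.

The result has limits. Unlike SXZ, we approximate efficient payoffs, and we give no useful bound on the discount factor. We do not claim that Assumption 1 is necessary, and with three or more players it requires many signals. The weakest condition on the marginal distributions that yields the same conclusion remains to be found.

## Appendix

**Proof of Proposition 1.** Put $w_i^x=(1-\delta)V_i^x/(1-\delta^{\bar T})$, which tends to $V_i^x/\bar T$ as $\delta\to1$. By Condition 2 and boundedness, for $\delta$ near 1 the number
$$w_i^{x_{i-1}}+(1-\delta)\delta^{-\bar T}\Big(R_i-\sum_{t<\bar T}\delta^t\hat U_i^t\Big)$$
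always lies in $[w_i^B,w_i^G]$. The keeper draws his next state $x'$ so that $\mathbb Ew_i^{x'}$ equals this number.

The estimates are unbiased. So $i$'s expected discounted payoff in the block plus $\delta^{\bar T}\mathbb Ew_i^{x'}$ equals $(1-\delta)\mathbb ER_i+\delta^{\bar T}w_i^{x_{i-1}}$. By Condition 1 this is at most $w_i^{x_{i-1}}$, with equality under both $\sigma_i^G$ and $\sigma_i^B$. Iterating over blocks, the prescribed strategy is optimal at the start of every block, whatever the opponents' states, and yields $w_i^{x_{i-1}}$. Independent draws of the initial states give every payoff in $\prod_i[w_i^B,w_i^G]$.

It remains to specify beliefs, and the actions of deviators before the final stage. Let every action tremble with a common probability tending to zero. Proceed by induction on dates, passing to a diagonal subsequence along which beliefs converge. Beliefs at a date depend only on behavior at earlier dates. At each date, a deviator takes the first action of a continuation that maximizes his expected score. By Condition 3, this maximization does not depend on how other deviators will behave, so the definition is not circular.

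Now consider a player who has not deviated, before the final stage. His belief is a mixture of two kinds of conditional belief. Under the first, someone else has deviated, and he is indifferent by Condition 3. Under the second, the opponents have states $x_{-i}$ and have not deviated. If such an event has positive weight, his history in the block has positive probability under $\sigma^x$, and his conditional belief is the Bayesian one. His prescription is then optimal by Condition 1. In the final stage everyone is indifferent.

Finally, a player's own coins carry no information about the others beyond his observations. Averaging them out along the trembles gives a sequential equilibrium in behavior strategies. $\Box$

**Proof of Proposition 2.** Move from a minmax profile against $i$ to the opponents' part of $i$'s best profile, changing one opponent's mixed action at a time, linearly. Along this path $i$'s best-response payoff is continuous. It has finitely many affine pieces, each with a single action that is a best response throughout the piece. Its range contains $v_i$ in its interior.

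Choose $w',w''$ in the interior of the range, with average $v_i$, such that neither is the value at an endpoint of a piece. Each is attained inside a nonconstant piece. For small $\eta$, the first piece attains $w'\pm\eta$ and the second attains $w''\pm\eta$. Use the first piece in odd periods and the second in even periods. $\Box$

**Proof of Proposition 3.** By compactness it suffices to prove two exact statements. First, a balanced frequency that lies on a plane is the center of $\omega$. Second, planes of different players meet only at centers.

The estimators recover a signed product profile $\gamma$ linearly from $p_j(\gamma)$. If a point lies on planes of two different players, every coordinate of its profile is therefore a scheduled action of some candidate. This proves the second statement.

For the first, let $\alpha=\alpha^{\omega,k}$ and $p=p_j(\alpha)$, which is positive on $Z_j$. Balance says that
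$$\sum_z\nu(z)\,p_j(a_i,\alpha_{-i})(z)/p(z)=1\quad\text{for all }i\ne j\text{ and }a_i.$$
Thus, in the inner product $\sum_z f(z)g(z)/p(z)$, the vector $\nu-p$ is orthogonal to every vector $p_j(\gamma_i,\alpha_{-i})-p$. If $\nu$ lies on a plane of $\omega$, then $\nu-p$ is itself such a vector, so $\nu=p$. This settles rounds $k\ge2$.

In round 1, $\nu$ may lie on a plane of another candidate. Write $\nu=p_j(\alpha+d)$, where $d_j=0$. Then $\nu-p=\mathcal Ld+O(\|d\|^2)$, with $\mathcal L$ linear and injective. Since $\nu-p$ is orthogonal to $\mathcal Ld$, either $d=0$ or $\|d\|\ge c$. The constant is uniform over $\alpha$ near the uniform profile.

Suppose the second case occurred for a sequence of announcements converging to the uniform profile. In the limit we would have a frequency that is balanced for the uniform profile, lies on one of its planes, and differs from its center. We have just excluded this. So any distinct announcements close enough to uniform will do. $\Box$

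**Proof of Proposition 4.** Fix $i,k,\omega,s$ and write $\alpha=\alpha_{-i}^{\omega,k}$. The frequencies $\nu$ that satisfy $e_i(\nu)\le2r'$ and for which (ii) fails form a compact set $\mathcal C$.

Under the ordinary rule, $s_j$ arises only if $\nu_j$ lies in a closed set $F_j$, defined as follows. We require $e_j\le r'$. For a calm status we also require distance at most $2r$ from its center. For a suspecting status we require distance at least $2r$ from every center. The set $F_j$ lies in the open set of frequencies that permit $s_j$.

For a distribution $q$ on profiles $z=(a,y)$ with $\rho(y|a)>0$, with marginals $q_j$ on $Z_j$, put
$$H_\alpha(q)=\sum_zq(z)\log\frac{q(z)}{q_i(z_i)\,\alpha(a_{-i})\,\rho(y|a)}\ \ge0,$$
$$H^*(\nu)=\min\{H_\alpha(q):q_i=\nu,\ q_j\in F_j\text{ for all }j\ne i\}.$$
The minimum of the empty set is $+\infty$. The function $H^*$ is lower semicontinuous. Counting the sequences with each joint frequency gives
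$$K_s(h)\le(m+1)^Ce^{-mH^*(\nu)}.\tag{2}$$

Fix $\nu^0\in\mathcal C$. If $H^*(\nu^0)=\infty$, the constraints are infeasible throughout a neighborhood of $\nu^0$, and $K_s=0$ there. Otherwise let $q$ attain the minimum. We improve on it in two steps.

First, let $\alpha'_j$ be the average of $\alpha_j$ and the distribution of $a_j$ under $q$. By convexity of relative entropy, $H_{\alpha'}(q)\le H_\alpha(q)$. Equality holds only if each of those distributions equals $\alpha_j$.

Second, let $q'$ minimize
$$H_{\alpha'}(q')+\kappa\sum_{j\ne i}\|q'_j-q_j\|_2^2\quad\text{subject to }q'_i=\nu^0.$$
The minimum is at most $H^*(\nu^0)$. For large $\kappa$, each $q'_j$ is therefore close enough to $q_j$ to permit $s_j$. Since $x\log x$ has slope $-\infty$ at zero, $q'$ is positive at every possible $z$ with $\nu^0(z_i)>0$. The first-order conditions give
$$q'(z)=\nu^0(z_i)\,\frac{\rho(y|a)\prod_{j\ne i}\alpha'_j(a_j)f_j(z_j)}{\Xi(z_i)},\qquad f_j=e^{-2\kappa(q'_j-q_j)},\tag{3}$$
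where $\Xi(z_i)>0$ is the sum of the numerator over $z_{-i}$.

We claim that $H_{\alpha'}(q')<H^*(\nu^0)$. If not, both steps hold with equality. Then $\alpha'=\alpha$, $q'_j=q_j$ and $f_j=1$, and each $a_j$ has distribution $\alpha_j$ under $q'$. By (3), $\nu^0$ is balanced. Proposition 3 then puts $\nu^0$ at distance less than $r$ from $p_i(\alpha^{\omega,k})$.

Averaging posteriors does not increase distances, and it maps $p_i(\alpha^{\omega,k})$ to $p_j(\alpha^{\omega,k})$. Hence each $q_j$ is at distance less than $r$ from $j$'s center for $\omega$. Since $q_j\in F_j$, the status $s_j$ is calm with guess $\omega$. So (ii) holds, contrary to $\nu^0\in\mathcal C$. This proves the claim.

Form a template $\tau$ from $\alpha'$, $f$ and small balls around the $q'_j$. By the acceptance rule,
$$\Lambda_\tau(h)=\mathbb P^\tau(Q|h)\exp\Big(m\Big[\langle\nu,\log\Xi\rangle-\sum_{j\ne i}\max_{\nu_j\in Q_j}\langle\nu_j,\log f_j\rangle\Big]\Big).\tag{4}$$
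At $\nu=\nu^0$ and radius zero, the bracket equals $-H_{\alpha'}(q')$, by (3).

Fix a small radius, and then a small neighborhood of $\nu^0$. On this neighborhood the bracket exceeds $-H^*(\nu)$ by a positive constant, and the mean frequencies under $\mathbb P^\tau(\cdot|h)$ are within a quarter radius of the $q_j'$. By Hoeffding's inequality, $\mathbb P^\tau(Q^\circ|h)\to1$ uniformly. By (2) and (4), for some $c_0>0$ and all large $m$, the template $\tau$ covers every $h$ with frequency in the neighborhood.

Take a finite subcover of $\mathcal C$ for each $(i,k,\omega,s)$, and use the least $c_0$. $\Box$

The proof of Proposition 5 uses a scoring rule whose value is additive.

**Lemma 1.** *Fix a positive vector $u^0$. Suppose that, given $h$, the $z_{-i}^t$ are independent, with probabilities proportional to $\rho(y^t|a^t)\prod_{j\ne i}u^0_j(z_j^t)$. For large $m$ there are functions $S(\theta')$ of the opponents' frequencies, bounded independently of $m$, and a function $g=O(1/m)$ on $Z_i$, such that*
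$$\mathbb E[S(\theta(h))|h]=\sum_tg(z_i^t),\qquad\mathbb E[S(\theta')|h]\le\sum_tg(z_i^t)-m^{-C}\quad\text{for }\theta'\ne\theta(h).$$

*Proof.* Let $\xi=(\xi_j(z_j))$ range over the unit cube. Put $u^\xi=u^0(1+\xi/m)$, coordinatewise, and
$$X_\xi=\prod_t\prod_{j\ne i}\big(1+\xi_j(z_j^t)/m\big),\qquad F_\xi(\theta(h))=\mathbb E[X_\xi|h]=\frac{P_h(u^\xi)}{P_h(u^0)}.$$
Both lie in $[1,e^n]$. Define
$$S(\theta')=\int\Big[1-\frac{X_\xi}{F_\xi(\theta')}-\log F_\xi(\theta')\Big]d\xi.$$
With $\theta=\theta(h)$ and $d_\xi=\log F_\xi(\theta)-\log F_\xi(\theta')$, we have
$$\mathbb E[S(\theta')|h]=-\int\log F_\xi(\theta)\,d\xi-\int(e^{d_\xi}-1-d_\xi)\,d\xi.$$
The first term is $\sum_tg(z_i^t)$, where $g(z)=-\int\log[P_z(u^\xi)/P_z(u^0)]\,d\xi$. The second integral vanishes if $\theta'=\theta$, and is always at least $c\int d_\xi^2\,d\xi$.

Let $\Pi_l$ be the irreducible factors. None vanishes at $u^0$, and
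$$d_\xi=\sum_l(\theta_l-\theta'_l)\log\big[\Pi_l(u^\xi)/\Pi_l(u^0)\big].$$
The analytic functions $\log[\Pi_l(u)/\Pi_l(u^0)]$ are linearly independent near $u^0$. Indeed, a relation with coefficients $c_l$ gives $\sum_lc_l\nabla\Pi_l/\Pi_l=0$. Then $\Pi_l$ divides $c_l\nabla\Pi_l$, which forces $c_l=0$.

Their Taylor polynomials of some fixed degree $E$ are therefore linearly independent. It follows that
$$\Big(\int d_\xi^2\,d\xi\Big)^{1/2}\ge\|\theta-\theta'\|\,(cm^{-E}-Cm^{-E-1}).$$
Since $\|\theta-\theta'\|\ge1$ when $\theta'\neq\theta$, the lemma follows. $\Box$

**Proof of Proposition 5.** Encode a summary in $O(\log m)$ bits, and send each bit by repeating one of two actions $\lceil\sqrt m\,\rceil$ times. Using an estimator, the keeper decodes a summary $\hat\theta$. If a codeword is sent, he errs with probability at most $e^{-c\sqrt m}$.

*The first slot.* Append one period to the code. Let $\hat\imath$ be the keeper's estimate of the indicator that $i$ plays a fixed action $a^+$ in that period. Take $S$ from Lemma 1 with $u^0_j=\alpha^\tau_jf_j$, and put
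$$B_\tau=e^{-\sqrt m}\Big[S(\hat\theta)+\hat\imath\,\big(1_{Q^\circ}-\tfrac12\big)+\sum_t\mu_t\hat a^t\Big].$$
Here $i$'s actions are numbered by integers, $\hat a^t$ estimates the number of his action in period $t$ of the slot, and $\mu_t\in[0,e^{-\sqrt m}]$.

Choose the $\mu_t$ backward in time to break ties. In each period there are $e^{o(m)}$ decision nodes, counting all summaries. For a given node and pair of actions, the values of $\mu_t$ that bring the two continuation values of the bracket within $\Delta$ of each other lie in an interval of length $2\Delta$. For a suitable $\Delta=e^{-o(m)}$, these intervals do not cover $[0,e^{-\sqrt m}]$. We obtain a unique optimal plan for each $\theta$, with the margin asserted in (i).

The last action of this plan depends only on $\theta$. Let $\Theta^+$ be the set of summaries for which it is $a^+$. For large $m$, this set contains every summary covered by $\tau$. Moreover, every $\theta\in\Theta^+$ satisfies $\mathbb P(Q^\circ)\ge\mathbb P(Q)/3$, where $\mathbb P=\mathbb P^\tau(\cdot|h)$ and $\theta(h)=\theta$.

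We claim that $\mathbb P(Q)\ge1-e^{-cm}$ on $\Theta^+$. We use the Loomis–Whitney inequality for product probability measures (Finner, 1992). It states that if $\mathcal A$ is an event in a product of $d$ spaces, and $\mathcal A_l$ is the set obtained from $\mathcal A$ by freeing coordinate $l$, then $\mathbb P(\mathcal A)^{d-1}\le\prod_l\mathbb P(\mathcal A_l)$.

Split the round into $d$ nearly equal groups of periods. Take $d$ fixed but so large that changing one group cannot move the frequencies from $Q^\circ$ to outside $Q$. Then
$$\mathbb P(Q^\circ)^{d-1}\le\mathbb P(Q)^d\le\big(3\,\mathbb P(Q^\circ)\big)^d,$$
so $\mathbb P(Q^\circ)\ge3^{-d}$. By Hoeffding's inequality the mean frequencies are within $o(1)$ of $Q^\circ$. A second application of that inequality proves the claim.

On $\Theta^+$, conditioning on $Q$ thus changes the expectations in Lemma 1 by only $O(e^{-cm})$. The optimal plan does at least as well as the true codeword followed by the same last action. Hence $m^{-C}\Pr(\hat\theta\ne\theta)=O(e^{-c\sqrt m})$.

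The matrix with entries $\Pr(\hat\theta=\theta'\mid\text{plan for }\theta)$, for $\theta,\theta'\in\Theta^+$, is therefore within $o(1)$ of the identity in the maximum-row-sum norm. Apply its inverse to $\lambda_\tau$, and extend the result by zero outside $\Theta^+$. This gives a function $\psi'$ with $|\psi'|\le2Je^{-c_0m}$ and $\mathbb E\psi'(\hat\theta)=\lambda_\tau(\theta)$ for $\theta\in\Theta^+$.

Put $\psi_\tau=\hat\imath\,\psi'(\hat\theta)$. Given the earlier periods, $\hat\imath$ has mean 1 if $\theta\in\Theta^+$. Otherwise it has mean 0, and $\lambda_\tau(\theta)=0$ as well. So $\psi_\tau$ has the required expectation. The factor $\hat\imath$ is bounded, and we absorb it by slightly decreasing the constant $c_0$ in the bound of (ii). This proves (ii).

*The second slot.* Testing does not depend on signals, so Lemma 1 applies exactly, with $u^0_j=\alpha^\tau_j$. Let $S'$ and $g_\tau$ be the resulting functions, and put $\Gamma(\theta(h))=\sum_tg_\tau(z_i^t)$.

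For a function $\zeta$ on summaries with $\|\zeta\|_\infty\le m^{-C}/2$, let $\Phi^\zeta(\theta)$ be the maximal expectation of $S'(\hat\theta)+\zeta(\hat\theta)$. By Lemma 1 and the accuracy of the code,
$$\Gamma+\zeta-O(e^{-c\sqrt m})\le\Phi^\zeta\le\Gamma+\zeta.$$
Also $\pi_\tau\Phi_\tau=O(e^{-\sqrt m})$. So the continuous map
$$\zeta\mapsto\zeta+\Gamma-\pi_\tau\Phi_\tau-\Phi^\zeta$$
sends the cube $\|\zeta\|_\infty\le m^{-C}/2$ into itself. By Brouwer's theorem it has a fixed point $\zeta$. Take $B'_\tau=S'(\hat\theta)+\zeta(\hat\theta)$, with any plan that is optimal at every history. The fixed-point equation is (iii). $\Box$

**Proof of Proposition 6.** Fix pure actions for all players other than $i$ and $i-1$. Give each of these two a pair of actions, labelled $\pm1$.

Suppose that $y_i$ and $y_{i-1}$ are dependent at one of the four resulting profiles, and use that pure profile. Choose $F(y_{i-1})$ such that $\mathbb E[F|y_i]$ is not constant. Let $\mu$ be its minimum, attained at $y_i^*$. Take
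$$\phi_i=\frac{F-\mu}{\mathbb EF-\mu},\qquad\phi'_i=\frac{1\{y_i=y_i^*\}}{\Pr(y_i^*)}.$$

Suppose instead that the two signals are independent at all four profiles, and let both players mix equally. For each $a_i$, the function $y_i\mapsto\mathbb E[a_{i-1}|a_i,y_i]$ has mean zero. By Assumption 1 it is not constant. So there is $\kappa(a_i)>0$ with
$$\min_{y_i}\big(1+\kappa(a_i)\,a_i\,\mathbb E[a_{i-1}|a_i,y_i]\big)=0.$$
Let $\phi_i$ be the keeper's estimator of $1+\kappa(a_i)a_ia_{i-1}$. By independence, $\mathbb E[\phi_i|z_i]$ is the expression being minimized.

This expression vanishes at two observations, one for each $a_i$. The values of $\mathbb E[a_{i-1}|z_i]$ at these observations have opposite signs. Some positive combination $\phi_i'$ of their indicators therefore has $\mathbb E\phi_i'=1$ and $\mathbb E[\phi_i'a_{i-1}]=0$. Hence $\mathbb E[\phi_i'|a_{i-1}]=1$. $\Box$

**Proof of Proposition 7.** Consider a round in which $i$'s opponents play a fixed mixed profile $\alpha_{-i}$ throughout. Finitely many such profiles can occur. Call the round *regular* if there is a single signed $\gamma_i$, with sum 1, such that
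$$\|\nu_j-p_j(\gamma_i,\alpha_{-i})\|\le r'\quad\text{for all }j\ne i.$$

Consider the linear space of tuples $\xi=(\xi_j)_{j\ne i}$ such that $\sum_j\xi_j(z_j)$ has mean zero under $(a_i,\alpha_{-i})$ for every $a_i$. Take a finite spanning set that is closed under negation. There is $\zeta>0$ such that, in every irregular round, $\sum_j\langle\xi_j,\nu_j\rangle>\zeta$ for some member $\xi$ of this set.

Let $\kappa=m^{-3/4}$. For each such $\xi$ choose $g=O(\kappa^2)$ on $Z_{i-1}$ with
$$\mathbb E\Big[e^{\kappa\sum_j\xi_j(z_j)}\big(1+g(z_{i-1})\big)\,\Big|\,a_i,\alpha_{-i}\Big]=1\quad\text{for all }a_i.$$
This is possible because the error at $g=0$ is $O(\kappa^2)$, and the linear system for $g$ is a small perturbation of a surjective one.

Let $X_\xi$ be the product of the bracketed variable over the round. It depends only on the $\nu_j$, and it has mean 1 however $i$ plays. It equals $\exp\big(m^{1/4}\sum_j\langle\xi_j,\nu_j\rangle+o(1)\big)$. Define $\chi$ as the sum of $e^{-\zeta m^{1/4}/2}(X_\xi-1)$ over all such rounds and all $\xi$. Then $\chi$ has mean zero and the stated bounds, and $\chi\ge1$ if any such round is irregular.

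Now let $I=0$ and $\chi<1$. In a regular round, every opponent's estimates are within $O(r')$ of their values under $(\gamma_i,\alpha_{-i})$. If $r$ is small enough, the following statements hold by induction on the rounds before the fallback.

- All opponents guess $x_{-i}$ correctly.
- If some opponent ends a round calm with guess $\omega$, then $\gamma_i$ is within $O(r)$ of $\alpha_i^{\omega,k}$. Hence all opponents have guess $\omega$, and the round is not bad.
- If some opponent begins a round calm, no earlier round was bad, so all opponents follow a common schedule. His frequency is then within $r'$ of an $i$-plane. He does not retire, and by Proposition 3(ii) he can suspect only $i$.
- When the keeper sounds the alarm, all opponents already suspect $i$. They all detect the alarm, and none detects it earlier. So the fallback is on from the next round.

Before the fallback, every round is thus free of the alarm and not bad, with at most three exceptions. These are the round in which the keeper becomes suspicious, the round that triggers the alarm, and the alarm round.

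By Proposition 2, rounds in which the fallback is on contribute zero to $Tv_i^{x_{i-1}}+D-\sum_{t<T}\hat U_i^t$. What remains is the sum of $v_i^{x_{i-1}}-\hat U_i^t$ over earlier periods. Replace the estimates in the three exceptional rounds by scheduled payoffs, at a cost of at most $2Mm$ each. Every complete cycle then contributes with the favorable sign. Round 1 and the incomplete cycle contribute at most $2MKm$. $\Box$

**Proof of Theorem 1.** Choose $\eta$, the fallbacks, the schedules, $r$ and $r'$ as above. Then choose $L$ with $(C_1+1)/L<\eta/8$, choose $\varepsilon$ with $5MnL\varepsilon<\eta/8$, and take $\mathcal T$ from Proposition 4. Let $m$ be large. The block length is $\bar T=T+o(m)$.

Steps 1–3 verify Condition 1 for the ideal score. Fix $x$, and suppose that $i$'s opponents follow their prescriptions.

*Step 1: reports.* Fix any possible history of $i$ in the rounds, followed by lottery actions in the prescribed supports. All terms of (1) that depend on his report contain the factor $\varphi_i$. When $\varphi_i\ne0$, all earlier reporters are silent. His observations in their slots therefore only multiply his objective by a nonnegative constant. By Proposition 6, so do his lottery observations, and the constant is zero if he is to be silent. We may thus disregard $\varphi_i$.

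A round affects the opponents' play in later rounds only through their statuses. Conditional on acceptance or testing of $\tau$, player $i$'s posterior about $\tau$'s round is therefore the one used in Proposition 5, whatever he saw in other rounds.

Consider a one-period departure in the first slot of $\tau$. It matters only if $\tau$ is accepted. Conditional on that event, it lowers the expected bet by at least $e^{-o(m)}$, and it changes $WD$ by $O(Te^{-cm})$. So it is unprofitable. A departure in the second slot affects only $B'_\tau$, and is also unprofitable. Hence the prescribed plans are optimal. Given the play in the rounds, the $\psi_\tau$ of the accepted templates are then independent, with means $\lambda_\tau(\theta)$.

*Step 2: lotteries.* If $i$ stays within the supports, each factor of $\varphi_i$ has conditional mean 1. He is therefore indifferent among these actions. Leaving a support costs $\sqrt m$ and gains $O(1)$. So the prescribed lottery actions are optimal, and we may replace $\varphi_i$ by 1 in computing expectations.

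*Step 3: rounds.* Let $i$ use any strategy in the rounds, followed by the prescribed continuation. The terms $I$ and $\chi$ have constant expectations. Given that $\tau$ is in force, Proposition 5(iii) shows that its bets and its charge have total expectation
$$2^{-(n-1)}\,\mathbb E\sum_t\big(g_\tau(z_i^t)-\hat g_\tau^t\big)=0.$$
Only $\mathbb E[WD]$ remains. We sum over paths of the opponents' statuses.

In a situation for $i$, the net weight of history $h$ and transition to outcome $s$ is
$$(1-\varepsilon)^{n-1}K_s(h)-\Big(\frac{\varepsilon}{2|\mathcal T|}\Big)^{n-1}\sum_\tau\lambda_\tau(\theta(h))\,\Lambda_\tau(h),\tag{5}$$
where the sum is over templates with that situation and outcome. By the definition of $\lambda_\tau$, this is zero if one of these templates covers $h$, and is $(1-\varepsilon)^{n-1}K_s(h)$ otherwise. All other transitions involve no accepted template for $i$, so their weights are nonnegative too.

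The weight of a path is the product of its transition weights. Hence $\mathbb E[WD]$ is a nonnegative combination of terms
$$U_i\big(a_i^t,\beta^{x_{i-1}}_{-i}(t)\big)-U_i\big(b_i(t),\beta_{-i}^{x_{i-1}}(t)\big)\le0.$$

We show that the prescribed strategy attains zero. Paths on which an opponent retires never reach the fallback, so discard them. We claim that, as long as $i$ has not retired, one of two cases holds after each round:

- every remaining path has weight zero; or
- $i$ is calm with guess $x$, and the only path that can have positive weight is the one on which all opponents have stayed calm with guess $x$.

The first case persists once it holds. In round 1, or starting from the second case, suppose that $i$ ends the round without retiring. His frequency $\nu$ permits his new status, whether or not his coin was special. In particular, $e_i(\nu)<2r'$.

By Proposition 4 and (5), a transition can have positive weight only if it leaves all opponents calm with guess $x$ and $\|\nu-p_i(\alpha^{x,k})\|<r$. Such a frequency permits only the status of being calm with guess $x$. This proves the claim.

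The fallback thus has weight zero in every round that $i$ begins without having retired. After retiring he plays safe. So $\mathbb E[WD]=0$ under his prescribed strategy, and Condition 1 holds for $R_i^*$ with
$$V_i^{x_{i-1}}=Tv_i^{x_{i-1}}\mp\big[(C_1+1)m+5MT\,\mathbb EI\big].$$
Here $\mathbb EI=1-(1-\varepsilon)^{(n-1)L}$. For large $m$, our choices of $L$ and $\varepsilon$ give
$$V_i^B/\bar T<v_i-\eta/2,\qquad V_i^G/\bar T>v_i+\eta/2.\tag{6}$$

*Step 4: bounds.* The bets, the charges, the term $\sqrt m\,N$ and $\sum_{T\le t<\bar T}\hat U_i^t$ are all uniformly $o(m)$. If $I=0$ and $\chi<1$, then $W=1$, Proposition 7 applies, and $5MT\chi\ge-o(1)$. Otherwise $5MT(I+\chi)\ge4MT$, while
$$\Big|Tv_i^{x_{i-1}}+WD-\sum_{t<T}\hat U_i^t\Big|\le4MT.$$
In both cases,
$$\pm\Big(R_i^*-\sum_{t<\bar T}\hat U_i^t\Big)\le-m/2.\tag{7}$$

*Step 5: testimony.* Given the keeper's own data, regard $R_i^*$ as a function $R_i^*(d)$ of the bit string $d$ of the other opponents' files. Set $R_i^*(d)=\mp(M\bar T+m)$ if the keeper deviated before the testimony, or if $d$ and his data could not arise without a deviation by some opponent of $i$. This includes every $d$ that announces a deviation. Now (7) holds for every $d$, and $|R_i^*(d)|\le e^{Cm^{1/4}}$.

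Let $F(a)=1$ if the speaker plays his action for bit 1, and $F(a)=-1$ otherwise. In each period the keeper tosses a private coin that shows 1 with probability $\frac12+\kappa\hat F$, for a small fixed $\kappa>0$. Given the past and the actions, it shows 1 with probability $\frac12+\kappa F(a)$, which depends only on the speaker's action.

The keeper decodes each bit by majority and obtains a string $\hat d$. Whatever $i$ does, the bits are wrong independently, with a common probability $\epsilon_m\le e^{-c\sqrt m}$. Put
$$R_i=\sum_dR_i^*(d)\prod_{l}\frac{1\{\hat d_l=d_l\}-\epsilon_m}{1-2\epsilon_m}.$$
For $n=2$ the string is empty and $R_i=R_i^*$.

Given everything before the testimony, the expectation of $R_i$ is $R_i^*$ evaluated at the true files. This gives Condition 1. There are $O(\log m)$ bits, so $R_i=R_i^*(\hat d)+o(1)$ uniformly, and (7) gives Condition 2.

Player $i$'s actions during the testimony do not affect the distribution of the coins that enter $R_i$. If another player deviated earlier, the ideal score at the true files is a constant. This gives Condition 3.

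By (6) and Proposition 1, the cube $v+[-\eta/2,\eta/2]^n$ lies in $E(\delta)$ for all $\delta$ near 1. The interiors of finitely many such cubes cover $V$. $\Box$
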